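\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathbb M}
\newcommand{\BB}{\mathbb B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}

\title{On the C$^*$-tensor product of II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spatial C$^*$-tensor product of two, or finitely many, arbitrary II$_1$ factors has real rank zero, stable rank one and strict comparison with respect to its trace. The same holds for $M\otimes N\otimes C$ whenever $M,N$ are non-amenable II$_1$ factors and $C$ is a simple unital C$^*$-algebra with a unique tracial state. No exactness or separability is assumed.
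\end{abstract}

\maketitle

\section*{Introduction}

Every von Neumann algebra has {\it real rank zero} ([BP91]): its self-adjoint elements are norm limits of self-adjoint elements with finite spectrum. A II$_1$ factor also has {\it stable rank one}, i.e., its invertible elements are norm dense, and its projections are compared by the trace.

Real rank zero need not pass to spatial C$^*$-tensor products ([KO95]), even when both algebras are factors. Indeed, Osaka showed that it fails for $\BB(\ell^2)\otimes\BB(\ell^2)$ ([Os99]). (Throughout, $\otimes$ is the spatial tensor product, with no weak closure taken.) On the other hand, the product of a countably decomposable type III factor with a simple unital C$^*$-algebra is purely infinite and simple, hence of real rank zero (see Section 4.1 in [R02]).

We settle here the case of two II$_1$ factors. To our knowledge it was open even for $R\otimes R$, where $R$ is the hyperfinite factor. The difficulty is that a II$_1$ factor is never exact. The available regularity theorems for tensor products require a free product structure ([D99]), a nuclear factor ([SV26], [F26]), or else exactness or complete selflessness ([Oz25], [GJKPR26]).

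Recall that for positive elements $a,b$ one writes $a\precsim b$ if $a$ is a norm limit of elements $v^*bv$. Given a tracial state $\tau$, put $d_\tau(a)=\lim_n\tau(a^{1/n})$. The algebra has {\it strict comparison} with respect to $\tau$ if $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$, in all matrix algebras over it. The algebras below are simple and have a unique tracial state $\tau$.

\begin{theorem}
Let $A$ be one of the following C$^*$-algebras:
\begin{enumerate}
\item[(i)] $M_1\otimes\cdots\otimes M_k$, where $M_1,\dots,M_k$ are arbitrary $\mathrm{II}_1$ factors;
\item[(ii)] $M\otimes N\otimes C$, where $M,N$ are non-amenable $\mathrm{II}_1$ factors and $C$ is a simple unital C$^*$-algebra with a unique tracial state.
\end{enumerate}
Then $A$ has real rank zero, stable rank one and strict comparison with respect to $\tau$. Moreover, $\tau$ is its only normalized $2$-quasitrace.
\end{theorem}

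By a recent theorem of Robert ([Ro26]), these algebras are therefore selfless. It is asked in ([KE26]) whether the product of a selfless algebra $A_1$ with a simple monotracial algebra $A_2$ is always selfless. We thus get a positive answer when $A_1,A_2$ are II$_1$ factors, and also when $A_1=M\otimes N$ is as in (ii) and $A_2$ is arbitrary. This is discussed in Section 2.

The proof rests on a compression estimate (Lemma 1.8). If $0\leq b\leq1$ has small trace, then $\|qbq\|$ is small for some projection $q$ whose trace is bounded below {\it independently of} $b$. For amenable factors this follows from finite dimensional approximation and the paving lemmas in ([P22]).

When $M$ and $N$ are non-amenable, a boundary argument first replaces $b$ by an operator on $L^2N$ which has an average of $D$ unitary conjugates of small norm, with no control on $D$. We then use the spectral gap of $M$ to exchange an average of $D^2$ terms on the side of $N$ for an average of $D$ terms on the side of $M$, at the cost of an error $O(D^{-c})$, $c>0$. Going back and forth between the two factors brings the number of terms down to a constant, and the errors are summable. This alternation is modeled on the use of two devices for unbounded randomness expansion in quantum cryptography ([CY14], [CSW14]). No result from that theory is needed.

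\section{Proof of the Theorem}

Subalgebras are unital unless they are hereditary. A {\it list} is a finite family, repetitions allowed, and $\E$ denotes the average over a list. We write $\tr$ for the normalized trace on $\MM_K$, $\Tr$ for the usual trace on $\BB(H)$, and $\chi_I$ for the indicator function of $I$. For a list of unitaries $u=(u_i)$ in a II$_1$ factor $N\subset\BB(H)$, put
$$\rho(u)=\|\E_i\,u_i\otimes\bar u_i\|.$$
This is the norm of $\xi\mapsto\E_i\,u_i\xi u_i^*$ on the Hilbert--Schmidt operators, and it does not depend on $H$. The list of all products of length $r$ has $\rho\leq\rho(u)^r$.

We use the following known facts about a II$_1$ factor $N$.

\smallskip
\noindent(F1) (Theorem in [P22], for the inclusion $N\subset N$.) For $F\subset N$ finite and $\eps>0$, there is a partition of $1$ into $r\leq\lceil16\eps^{-2}\rceil\lceil4\eps^{-2}\rceil$ projections such that $\|\sum_ip_ixp_i-\tau(x)\|\leq\eps\|x-\tau(x)\|$, $\forall x\in F$. The map $x\mapsto\sum_ip_ixp_i$ is an average of $r$ inner automorphisms.

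\smallskip
\noindent(F2) (Lemmas 1.2 and 1.4 in [P22].) Let $Q\subset N$ be a subfactor of finite index, $x\in N$ a contraction with $E_{Q'\cap N}(x)=0$, $n\geq2$ and $\delta>0$. There are a partition $p_1,\dots,p_n\in Q$ of $1$ and projections $f_i\in p_iNp_i$ of trace $\leq\delta$ such that $\|p_ix(p_i-f_i)\|\leq2\sqrt{n-1}/n+\delta$. The support of $E_Q(f_i)$ has trace $\leq[N:Q]\delta$. Removing this support from the largest $p_i$, for $\delta$ small, we find a projection $q\in Q$ of trace $1/(2n)$ with $\|qxq\|\leq3n^{-1/2}$.

\smallskip
\noindent(F3) ([P92].) Given $m$ and a separable subalgebra of $N$, the ultrapower $N^\omega$ contains a copy of $\MM_m$ free from it.

\smallskip
\noindent(F4) ([C76].) $N$ is amenable if and only if $\rho(u)=1$ for all lists $u$. In that case every finite subset of $N$ can be approximated in $\|\cdot\|_2$ by elements of a matrix subalgebra. Amenability is invariant under amplifications.

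\smallskip
\noindent(F5) ([Ha07].) There is a constant $r_0$ such that every $\MM_K$ contains a list of at most $r_0$ unitaries $w_i$ with $\|\E_i\,w_ixw_i^*\|_2\leq\|x\|_2/2$ whenever $\tr(x)=0$. (The reference covers large $K$. For the remaining $K$, take the Weyl unitaries.)

\smallskip
We first show that non-amenability can be witnessed with constants independent of the factor. Say that $N$ satisfies $(H_n)$ if $\rho(u)>1-n^{-3}$ for all lists of $n$ unitaries. In that case any $n-1$ unitaries admit a Hilbert--Schmidt operator $\xi$ with
$$\|\xi\|_{\HS}=1,\qquad\|[u_i,\xi]\|_{\HS}\leq2/n.\eqno(1)$$
To see this, add $1$ to the list and use the identity $\sum_i\|\xi_i-\E_j\xi_j\|^2=n(1-\|\E_j\xi_j\|^2)$ for the unit vectors $\xi_i=u_i\xi u_i^*$. In the next three lemmas, $o(1)$ denotes a quantity bounded by a function of $n$ alone which tends to $0$.

\begin{lemma}
Let $N\subset\BB(H)$ satisfy $(H_n)$, let $B\subset N$ be a matrix subalgebra and let $u\in N$ be unitary. There is a finite rank operator $\xi\geq0$ commuting with $B$ such that $\|\xi\|_{\HS}=1$, $\|[u,\xi]\|_{\HS}=o(1)$ and $\|\Tr(\,\cdot\,\xi^2)|_N-\tau\|=o(1)$.
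\end{lemma}

\begin{proof}
Let $x\in N$ be a self-adjoint contraction. By (F1), there are at most $n/2$ unitaries $v_j$ with $\|\E_j\,v_j^*xv_j-\tau(x)\|=o(1)$. Apply (1) to $u$, the $v_j$, and the unitaries $w_i\in B$ of (F5). By (F5), the resulting $\xi$ is within $4/n$ of a Hilbert--Schmidt operator commuting with $B$. Normalize this operator and multiply it by its adjoint. We obtain a density operator $\sigma\in B'$ with $\|[u,\sigma]\|_1\leq\eta$ and $|\Tr(x\sigma)-\tau(x)|\leq\eta$, where $\eta=o(1)$ does not depend on $x$.

The densities $\sigma\in B'$ with $\|[u,\sigma]\|_1\leq\eta$ form a convex set. By the Hahn--Banach theorem in $N_*$, one of them satisfies $\|\Tr(\,\cdot\,\sigma)|_N-\tau\|\leq2\eta$. Approximate it by a normalized finite rank spectral truncation, and let $\xi$ be the square root of the latter. The Powers--St\o rmer inequality gives $\|[u,\xi]\|_{\HS}=o(1)$.
\end{proof}

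The next lemma turns $\xi$ into an intertwiner inside $N$, in the spirit of ([H85]).

\begin{lemma}
Let $N$ satisfy $(H_n)$, with $n$ larger than an absolute constant. Let $N=B\otimes Q$ with $B=\MM_K$, and let $u\in N$ be unitary. There are a matrix subalgebra $B_1\subset Q$, a contraction $d\in B\otimes B_1$ and unitaries $z,z'\in Q$ such that $\operatorname{Re}\tau(u^*zdz')>1/800$.
\end{lemma}

\begin{proof}
Take $\xi$ from Lemma 1.1, with $H=\mathbb C^K\otimes L^2Q$, and put $P_s=\chi_{(s,\infty)}(\xi^2)$. Then $\xi^2=\int_0^\infty P_s\,ds$. By Connes' inequality (Section 1.2 in [C76]),
$$\int_0^\infty\|[u,P_s]\|_{\HS}^2\,ds\leq2\|[u,\xi]\|_{\HS}=o(1).$$
There are finitely many distinct $P_s$, each of the form $1\otimes f$. Perturb their weights to be rational and the ranges of the $f$ to lie in $Q$. Allowing repetitions, we get projections $f_k$ whose ranks add up to an integer $m$, with orthonormal bases $(a_{k\alpha})_\alpha\subset Q$ of their ranges, such that
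$$\frac1{Km}\sum_k\|[u,1\otimes f_k]\|_{\HS}^2=o(1),\qquad\|h-1\|_1=o(1),\quad\text{where }h=\frac1m\sum_{k,\alpha}a_{k\alpha}a_{k\alpha}^*.$$
The compression of $u$ by $1\otimes f_k$ is the matrix with entries $d^k_{\beta\alpha}=E_B(a_{k\beta}^*ua_{k\alpha})\in B$. The first estimate therefore gives
$$\frac1m\sum_{k,\alpha}\Big\|ua_{k\alpha}-\sum_\beta a_{k\beta}d^k_{\beta\alpha}\Big\|_2^2=o(1).\eqno(2)$$

By (F3), take $\MM_m\subset Q^\omega$ free from the algebra generated by the $a_{k\alpha}$ and the entries of $u$. Let $e^k_{\alpha\beta}$ be matrix units for its diagonal blocks, of sizes $\operatorname{rank}f_k$, and put
$$p_k=e^k_{11},\qquad V=\sum_{k,\alpha}a_{k\alpha}e^k_{1\alpha}\in Q^\omega,\qquad d=\sum_{k,\alpha,\beta}d^k_{\beta\alpha}e^k_{\beta\alpha}.$$
Then $\|d\|\leq1$, $\|V\|_2=1$, and $\|uV-Vd\|_2^2$ is the left side of (2).

We now truncate $V$. Let $e=\chi_{[0,2]}(h)$, so that $\|V-eV\|_2^2=\tau((1-e)h)=o(1)$. For $y$ free from $\MM_m$ we have
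$$\tau(p_kyp_ly^*)\leq m^{-2}\|y\|_2^2+\delta_{kl}m^{-1}|\tau(y)|^2.$$
Apply this to $y=a_{k\alpha}^*ea_{l\beta}$. For each $k$ the Gram matrix of $(ea_{k\alpha})_\alpha$ is a contraction, so summing gives $\|eV\|_4^4\leq\tau(eh^2)+1\leq3$. Thus $V_1=eV\chi_{[0,20]}(|eV|)$ satisfies $\|V_1\|\leq20$ and, for large $n$, $\|V-V_1\|_2\leq0.1$ and $\|uV_1-V_1d\|_2\leq0.3$. Hence
$$\operatorname{Re}\tau(u^*V_1dV_1^*)\geq\|V_1\|_2(\|V_1\|_2-0.3)>1/2.$$
Lifting $\MM_m$ and $V_1/20$ to $Q$, we get the required inequality with contractions $z,z'$. A contraction in $Q$ is the mean of two unitaries, so $z,z'$ can be taken unitary.
\end{proof}

\begin{lemma}
There is an integer $\ell\geq1$ such that every non-amenable $\mathrm{II}_1$ factor contains a list of $2^\ell$ unitaries with $\rho\leq1/2$.
\end{lemma}

\begin{proof}
It suffices to show that $(H_n)$ implies amenability for all large $n$. One can then take $n$ to be a power of $2$ and pass to products of length $n^3$.

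So let $N$ satisfy $(H_n)$, and let $u_1,\dots,u_D$ be any unitaries in $N$. Write $N=B\otimes Q$ with $B=\MM_{2D}$. Lemma 1.2 gives elements $b_j=z_jd_jz_j'$ with $\operatorname{Re}\tau(u_j^*b_j)>1/800$. After enlarging the algebras $B_1$ to a common size and conjugating them in $Q$, we may assume that all $d_j$ lie in the same $B\otimes B_1$.

Apply Lemma 1.1 to $B\otimes B_1$ and the single unitary
$$Z=\operatorname{diag}(z_1,\dots,z_D,z_1',\dots,z_D')\in B\otimes Q.$$
Since $\xi$ commutes with $B$,
$$\E_j\big(\|[z_j,\xi]\|_{\HS}^2+\|[z_j',\xi]\|_{\HS}^2\big)=2\|[Z,\xi]\|_{\HS}^2=o(1).$$
Since it also commutes with the $d_j$, we get $\E_j\|[b_j,\xi]\|_{\HS}=o(1)$. Hence
$$\operatorname{Re}\E_j\Tr(\xi u_j^*\xi b_j)\geq\operatorname{Re}\E_j\Tr(u_j^*b_j\xi^2)-o(1)\geq1/800-o(1).$$
The sesquilinear form $\Tr(\xi y^*\xi x)$ is positive. By Cauchy--Schwarz, for large $n$,
$$\rho(u)\geq\E_j\Tr(\xi u_j^*\xi u_j)\geq10^{-6}.$$
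This holds for every list, in particular for lists of long products. So $\rho(u)=1$ for all $u$, and $N$ is amenable by (F4).
\end{proof}

Spectral gap will be used in the following form.

\begin{lemma}
For any list of unitaries $g_i\in\BB(H)$ there are operators $0\leq S_i\leq1$ with $\E_iS_i\leq\rho(g)$ and $\E_i\,g_i(1-S_i)g_i^*\leq\rho(g)$.
\end{lemma}

\begin{proof}
For densities $\sigma_1,\sigma_2$ on $H$, consider the normal states $\varphi(S)=\E_i\Tr(\sigma_1S_i)$ and $\psi(S)=\E_i\Tr(\sigma_2g_iS_ig_i^*)$ on $\bigoplus_i\BB(H)$. By the Powers--St\o rmer inequality,
$$\|\varphi-\psi\|\geq2-2\,\E_i\Tr(\sigma_1^{1/2}g_i^*\sigma_2^{1/2}g_i)\geq2-2\rho(g).$$
The states $\varphi$ form a convex set, and so do the states $\psi$. By Hahn--Banach there is a single $0\leq S\leq1$ with $\varphi(S)+\psi(1-S)\leq\rho(g)$ for all $\sigma_1,\sigma_2$.
\end{proof}

Put $\kappa=50\ell$, $\mathcal D=\{2^{2\kappa k}\mid k\geq1\}$ and $\gamma(D)=(5\kappa)^{1/2}D^{-1/(16\kappa)}$. Let $(p_j)$ be a partition of $1$ into projections of equal trace in a factor $M$, and let $\cB$ be a unital C$^*$-algebra. We call $X\in M\otimes\cB$ {\it diagonal} if $X=\sum_jp_j\otimes X_j$ with $0\leq X_j\leq1$, and we then write $\widetilde X=1\otimes\E_jX_j$.

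The next lemma exchanges $D^2$ terms for $D$ terms. Its proof uses matrix-controlled unitaries, as in the zig-zag product ([RVW02]). It also uses one random choice for several blocks, as is customary for the block sources of ([CG88]).

\begin{lemma}
Let $D\in\mathcal D$, let $M$ be a non-amenable $\mathrm{II}_1$ factor and let $(p_j)$ be a partition of $1$ in $M$ into $D^2$ projections of equal trace. There are a C$^*$-algebra $\cB_0\supset M$, unitaries $u_1,\dots,u_D\in M$ and projections $P_1,\dots,P_D\in\cB_0$ such that $\E_sP_s\leq\gamma(D)^2$ and
$$\|X^{1/2}(u_s(1-P_s)\otimes1)\|\leq\|\widetilde X\|^{1/2}+\gamma(D)$$
for all $s$, all $\cB$ and all diagonal $X\in M\otimes\cB$.
\end{lemma}

\begin{proof}
Write $D=n^{2\kappa}$ and put $L=n^{5\ell}$, $K=L^2$, so that $K^5=n^\kappa$. Decompose $M=\MM_K^{\otimes\kappa}\otimes Q$, with $Q\subset\BB(H)$, and let $\cB_0=\MM_K^{\otimes\kappa}\otimes\BB(H)$. In the first two steps we work with one block $\MM_K\otimes\BB(H)$, and we write $E=\tr\otimes\mathrm{id}$.

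{\it Step 1.} By Lemma 1.3, $Q$ contains a list $(g_x)$, indexed by the field $\mathbb F_L$, with $\rho(g)\leq n^{-5}$. For $i$ in a fixed $n$-element subset of $\mathbb F_L$, put
$$W_i=\sum_{x=(x_1,x_2)\in\mathbb F_L^2}e_{xx}\otimes g_{x_1+ix_2}\in\MM_K\otimes Q.$$
We claim that there are projections $\Pi_i\in\MM_K\otimes\BB(H)$ such that
$$\Big\|\sum_i\Pi_i\Big\|\leq3,\qquad E(T_i)\leq n^{-7},\quad\text{where }T_i=W_i(1-\Pi_i)W_i^*.\eqno(3)$$

For $i\neq j$, the diagonal entries of $W_iW_j^*$ form the list of all $g_xg_y^*$, which has $\rho\leq n^{-10}$. Lemma 1.4 gives $0\leq S\leq1$ with $E(S)\leq n^{-10}$ and $E(W_iW_j^*(1-S)W_jW_i^*)\leq n^{-10}$. Do this once for each unordered pair, and put $S_{ji}=W_j^*SW_j$, $S_{ij}=1-S_{ji}$. Then $E(W_iS_{ij}W_i^*)\leq n^{-10}$ for all $i\neq j$.

Let $S_i=\sum_{j\neq i}S_{ij}$ and $\Pi_i=\chi_{[0,n^{-2}]}(S_i)$. Since $1-\Pi_i\leq n^2S_i$, the second part of (3) holds. For $i\neq j$,
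$$\|\Pi_i\Pi_j\|\leq\|\Pi_iS_{ij}\|+\|S_{ji}\Pi_j\|\leq2/n.$$
The norm of $\sum_i\Pi_i$ equals that of the matrix $(\Pi_i\Pi_j)_{i,j}$, so it is at most $3$.

{\it Step 2.} Let $z\in\MM_K$ be a unitary whose eigenvalues are the $n^4$-th roots of unity, with equal multiplicities. If $y\in\MM_K$ is a unitary of trace $0$ and $T\geq0$, then Schur's lemma gives
$$\int_{\mathcal U(K)}(vyv^*)^*\,T\,(vyv^*)\,dv=\frac{K^2E(T)-T}{K^2-1}\leq\frac43E(T).$$
Sum this over $y=z^l$, $0<l<n^4$. The $*$-preserving linear maps on $\MM_K$ form a real space of dimension $K^4$. By Carath\'eodory's theorem, the integral of the sum is a convex combination of at most $K^4+1$ of its values. Repeat a value of weight $\lambda$ exactly $\lfloor2K^5\lambda\rfloor$ times, and keep $K^5$ of the resulting terms. We get a list of $K^5$ unitaries $v_\sigma$ such that $z_\sigma=v_\sigma zv_\sigma^*$ satisfies
$$\E_\sigma\sum_{0<l<n^4}z_\sigma^{-l}Tz_\sigma^l\leq3n^4E(T),\qquad\forall T\geq0.$$
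By (3), the operators $Z_{i,\sigma}=\sum_{0<l<n^4}T_iz_\sigma^{-l}T_iz_\sigma^lT_i$ then satisfy $\E_\sigma Z_{i,\sigma}\leq3n^{-3}$.

Let $X\in\MM_K\otimes\cB$ be diagonal for the spectral partition of $z$. Write $X=\sum_lz^l\otimes c_l$, so that $1\otimes c_0=\widetilde X$ and $\sum_lc_lc_l^*\leq1$. In $\MM_K\otimes\BB(H)\otimes\cB$, consider the self-adjoint contraction $Y=v_\sigma Xv_\sigma^*-\widetilde X$. Then $T_iYT_i$ is the product of the row $(c_l)_{l\neq0}$ and the column $(T_iz_\sigma^lT_i)_{l\neq0}$. Hence $(T_iYT_i)^2\leq Z_{i,\sigma}$, and so $T_iYT_i\leq Z_{i,\sigma}^{1/2}$.

For a unit vector $\zeta$ we also have
$$\langle(Y-T_iYT_i)\zeta,\zeta\rangle\leq2\|(1-T_i)\zeta\|\leq n^{-1/2}+n^{1/2}\langle(1-T_i)\zeta,\zeta\rangle.$$
Since $W_i$ commutes with $\widetilde X$, we conclude that
$$W_i^*v_\sigma Xv_\sigma^*W_i\leq\widetilde X+\Delta_{i,\sigma},\qquad\Delta_{i,\sigma}=W_i^*Z_{i,\sigma}^{1/2}W_i+n^{-1/2}+n^{1/2}\Pi_i.\eqno(4)$$
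The operator $\Delta_{i,\sigma}\in\MM_K\otimes\BB(H)$ depends on neither $X$ nor $\cB$. By (3) and operator concavity of the square root, $\E_{i,\sigma}\Delta_{i,\sigma}\leq5n^{-1/2}$.

{\it Step 3.} After a unitary conjugation, $(p_j)$ is the product of the spectral partitions of $z$ in the $\kappa$ blocks, which has $n^{4\kappa}=D^2$ elements. A superscript $(m)$ will indicate an operator acting on the $m$-th block and on $H$. The index $s=(i_1,\dots,i_\kappa,\sigma)$ takes $n^\kappa K^5=D$ values. For each $s$ put $U_0=1$ and
$$U_m=W_{i_m}^{(m)}\cdots W_{i_1}^{(1)},\qquad v=v_\sigma^{\otimes\kappa},\qquad u_s=v^*U_\kappa,\qquad\Delta_s=\sum_{m=1}^\kappa U_{m-1}^*\Delta_{i_m,\sigma}^{(m)}U_{m-1}.$$
Since $U_{m-1}$ does not depend on $(i_m,\sigma)$, we have $\E_s\Delta_s\leq5\kappa n^{-1/2}$.

Let $X$ be diagonal, and let $X^{[m]}$ be obtained from it by applying $\tr$ to the blocks after the $m$-th. Use (4) in the $m$-th block, with coefficient algebra $\MM_K^{\otimes(m-1)}\otimes\cB$. It gives
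$$U_m^*vX^{[m]}v^*U_m\leq U_{m-1}^*\big(vX^{[m-1]}v^*+\Delta^{(m)}_{i_m,\sigma}\big)U_{m-1}.$$
Chaining these inequalities, we get $u_s^*Xu_s\leq\widetilde X+\Delta_s$. Take $P_s=\chi_{(n^{-1/4},\infty)}(\Delta_s)$. Then $\E_sP_s\leq5\kappa n^{-1/4}=\gamma(D)^2$ and $\|X^{1/2}u_s(1-P_s)\|^2\leq\|\widetilde X\|+n^{-1/4}$.
\end{proof}

Let $M$ be a II$_1$ factor and $A_0$ a unital C$^*$-algebra. Call a projection in $M\otimes A_0$ {\it standard} if it is unitarily conjugate to some $p\otimes1$ with $\tau(p)$ rational. If $B\subset A_0$ is a matrix subalgebra, then $M\otimes B$ is a II$_1$ factor, so all its projections of rational trace are standard. Thus, in $M\otimes N$, the notion does not change if we interchange $M$ and $N$, or move a matrix tensor factor from one to the other. Standard projections of a corner $pMp\otimes A_0$, with $\tau(p)$ rational, are standard in $M\otimes A_0$.

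\begin{lemma}
For every $\eps>0$ there is $D_0\in\mathcal D$ with the following property. Let $M,N$ be non-amenable $\mathrm{II}_1$ factors and $\cB\supset N$ a C$^*$-algebra. Let $X\in M\otimes\cB$ be diagonal for a partition of size $D_i=D_0^{2^i}$, where $i\geq0$ is arbitrary. Then there is a standard projection $q\in M\otimes N$ of trace $1/D_0$ with
$$\|X^{1/2}q\|\leq\|\widetilde X\|^{1/2}+\eps.$$
\end{lemma}

\begin{proof}
Put $\eps_i=2\sum_{l<i}\gamma(D_l)$, and choose $D_0$ so large that $\sup_i\eps_i\leq\eps$. We prove the estimate with $\eps_i$ in place of $\eps$, by induction on $i$, for all $M,N,\cB$ at once.

If $i=0$, view the $p_j$ as the diagonal matrix units of a copy of $\MM_{D_0}$ in $M$. Let $q$ be the matrix with all entries $1/D_0$. Then $qXq=q\widetilde X$.

Suppose the partition has size $D^2$, with $D=D_i$. Write $M=\MM_D\otimes M_1$ with all $p_j\in M_1$, and apply Lemma 1.5 to $M_1$. Put
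$$U=\sum_se_{ss}\otimes u_s\in M,\qquad P=\sum_se_{ss}\otimes P_s\in\MM_D\otimes\cB_0.$$
In $\MM_D\otimes\cB_0\otimes\cB$ we have $\|X^{1/2}U(1-P)\|\leq\|\widetilde X\|^{1/2}+\gamma(D)$.

Now regard the projection $P$ as a diagonal element of $(\MM_D\otimes N)\otimes\cB_0$, for a partition of size $D$. Apply the induction hypothesis to the factors $\MM_D\otimes N$ and $M_1\subset\cB_0$. It gives a standard projection $q_1\in M\otimes N$ of trace $1/D_0$ with $\|Pq_1\|\leq\gamma(D)+\eps_i$. The spatial norm is unchanged when $N$ is enlarged to $\cB$. Hence
$$\|X^{1/2}Uq_1\|\leq\|X^{1/2}U(1-P)\|+\|Pq_1\|\leq\|\widetilde X\|^{1/2}+\eps_{i+1},$$
and we take $q=Uq_1U^*$.
\end{proof}

To bring a general element to diagonal form, we need an analogue of Powers' averaging. The minimality argument below is adapted from the boundary approach to C$^*$-simplicity ([KK17], [H16]). The map $\Lambda$ is a Poisson transform, as in ([DP22]).

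\begin{lemma}
Let $N$ be a non-amenable $\mathrm{II}_1$ factor, $F\subset N$ finite and $\eps>0$. There are a projection $T\in\BB(L^2N)$ and finitely many $a_i\in N$ such that $\|TyT-\tau(y)T\|\leq\eps$, $\forall y\in F$, and
$$\sum_ia_ia_i^*=1,\qquad\Big\|\sum_ia_i^*a_i-1\Big\|\leq\eps,\qquad\sum_ia_i^*(1-T)a_i\leq\eps.$$
\end{lemma}

\begin{proof}
A self-adjoint contraction $y$ of trace $0$ is the real part of a unitary $y+is(1-y^2)^{1/2}$ of trace $0$, for a suitable symmetry $s$ in a maximal abelian subalgebra containing $y$. So we may assume that $F$ consists of unitaries of trace $0$. Fix $\eta>0$ with $2\eta^{1/4}\leq\min(\eps,1)$.

{\it Step 1.} We claim that there is a list of unitaries $w\in N$ for which all the lists $(wyw^*)_w$, $y\in F$, have arbitrarily small $\rho$. By (F1), there is a partition $p_1,\dots,p_r$ such that each $y\in F$ is close in norm to $y'=\sum_{i\neq j}p_iyp_j$. Let $w=\sum_i\zeta_ig_i$, where the $\zeta_i$ run over the cube roots of unity and each $g_i$ runs over a list of unitaries of $p_iNp_i$, all independently. With $G_i=\E\,g_i\otimes\bar g_i$, we have
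$$\E_w\,wy'w^*\otimes\overline{wy'w^*}=\sum_{i\neq j}G_i(y\otimes\bar y)G_j^*.$$
The norms $\|G_i\|$ can be made arbitrarily small, which proves the claim.

{\it Step 2.} Consider the nonzero weak$^*$ closed convex cones of positive functionals on $\BB(L^2N)$ that are invariant under all maps $\varphi\mapsto\varphi(a^*\cdot a)$, $a\in N$. By compactness of the state space, there is a minimal such cone $\cC$. By (F1), the weak$^*$ closed convex hull of the $\mathcal U(N)$-orbit of any state in $\cC$ contains a state extending $\tau$.

Take $\varphi\in\cC$ extending $\tau$, and apply Lemma 1.4 to the lists of Step 1. Averaging over $w$ and conjugating back, we find one $w$ and operators $0\leq S_y\leq1$ such that the state $\varphi_0=\varphi(w\cdot w^*)$ satisfies
$$\varphi_0(\Delta)<\eta,\qquad\text{where }\Delta=\sum_{y\in F}\big(S_y+y(1-S_y)y^*\big).$$

Let $\mathcal F$ be the set of maps $\Phi=\sum_ia_i^*\cdot a_i$ on $\BB(L^2N)$, with finitely many $a_i\in N$ and $\sum_ia_ia_i^*=1$. It is convex, closed under composition, and contains the inner automorphisms coming from $N$. We claim that
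$$\inf_{\Phi\in\mathcal F}\psi(\Phi(\Delta))\leq\varphi_0(\Delta)\quad\text{for every state }\psi\in\cC.\eqno(5)$$

By the remark on orbits, it is enough to treat the case $\psi|_N=\tau$. By minimality, $\varphi_0$ is a weak$^*$ limit of functionals $\sum_i\psi(a_i^*\cdot a_i)$. Restricting to $N$, we see that $h=\sum_ia_ia_i^*$ tends to $1$ weakly in $L^1N$. Passing to convex combinations, we may assume $\|h-1\|_1\to0$.

Replace each $a_i$ by $\max(h,1)^{-1/2}a_i$, and add the element $(1-h)_+^{1/2}$. The new family defines a map in $\mathcal F$. Its distance to the old family in $\bigoplus_iL^2N$ is at most $\|h-1\|_1^{1/2}$. Since $|\psi(b^*\Delta a)|\leq\|\Delta\|\|a\|_2\|b\|_2$, this proves (5).

By the minimax theorem, there is a single $\Phi\in\mathcal F$ with $\psi(\Phi(\Delta))\leq\eta$ for all states $\psi\in\cC$. Composing it with an average given by (F1), we may also assume $\|\Phi(1)-1\|\leq\eps$.

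{\it Step 3.} Define $\Lambda$ on $\BB(L^2N)$ by $\langle\Lambda(X)\hat a,\hat b\rangle=\varphi_0(b^*Xa)$, for $a,b\in N$. This is a unital positive $N$-bimodule map. Since $\varphi_0(a^*\cdot a)\in\cC$, we have $\Phi(\Lambda(\Delta))=\Lambda(\Phi(\Delta))\leq\eta$.

Let $T=\chi_{[0,\eta^{1/2}]}(\Lambda(\Delta))$. Then $\Phi(1-T)\leq\eta^{1/2}\leq\eps$. For $y\in F$ and $S=\Lambda(S_y)$ we have $S+y(1-S)y^*\leq\Lambda(\Delta)$, whence
$$\|TyT\|\leq\|ST\|+\|Ty(1-S)\|\leq2\eta^{1/4}\leq\eps.$$
\end{proof}

From now on $A=M\otimes A_0$, where $M$ is a II$_1$ factor and one of the following holds:
\begin{enumerate}
\item[(a)] $A_0=N\otimes C$, with $M,N,C$ as in part (ii) of the Theorem;
\item[(b)] $A_0=R_1\otimes\cdots\otimes R_k$, with $R_1,\dots,R_k$ amenable II$_1$ factors, $k\geq0$.
\end{enumerate}
This covers the Theorem, since a product of II$_1$ factors is of type (a) if two of them are non-amenable, and of type (b) otherwise. Both types are preserved by amplifying $M$.

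\begin{lemma}
For every $\eps>0$ there are $\delta,t\in(0,1)$, depending only on $\eps$ (and on $k$ in case {\rm(b)}), with the following property. If $b\in A$, $0\leq b\leq1$ and $\tau(b)<\delta$, then $\|qbq\|\leq\eps$ for some standard projection $q$ of trace $t$.
\end{lemma}

\begin{proof}
{\it Case} (a). Put $\delta=\eps/9$, where we may assume $\eps<1$. Choose an integer $r\geq4/\delta$, and let $D_0$ be given by Lemma 1.6 for the error $\delta^{1/2}$. We will obtain $t=1/(2rD_0)$. In the approximations below, $x$ runs over the first legs of a finite sum of elementary tensors close to the current $b$.

We first reduce to the case $\|E_{M\otimes C}(b)\|<\delta$. The algebra $C$ has the Dixmier property ([HZ84]), so there is a list of unitaries $u_j\in C$ with $\|\E_j\,u_j^*E_C(b)u_j\|<\delta$. By (F3), take a partition $(p_j)$ in $M$ into projections of equal trace, with $\tau(p_jx)$ close to $\tau(p_j)\tau(x)$. After conjugating $b$ by $\sum_jp_j\otimes1\otimes u_j$, we have $\|E_C(b)\|<\delta$.

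Next, if $\MM_m$ is free from $x$, averaging over its Weyl unitaries divides $\|x-\tau(x)\|_2$ by $m$. So by (F3) we can write $M=\MM_m\otimes Q$ with all $\|E_Q(x)-\tau(x)\|_2$ arbitrarily small. By Chebyshev's inequality, there is a projection $e\in Q$ of trace $1/2$ with all $\|(E_Q(x)-\tau(x))e\|$ small. Then $\|eE_{Q\otimes C}(b)e\|<\delta$. We replace $(M,N,b)$ by $(eQe,\MM_m\otimes N,ebe)$, which accounts for the factor $2$ in $t$.

Lemma 1.7 now gives a projection $P=1-T\in\BB(L^2N)$ with $\|TbT\|<\delta$, and elements $a_i\in N$ with
$$\sum_ia_ia_i^*=1,\qquad\Big\|\sum_ia_i^*a_i-1\Big\|\leq\frac1{2r},\qquad\sum_ia_i^*Pa_i\leq\frac1{2r}.$$
Since $\|b^{1/2}q\|\leq\delta^{1/2}+\|Pq\|$, it remains to find a standard $q\in M\otimes N$ of trace $1/(rD_0)$ with $\|Pq\|\leq2\delta^{1/2}$.

We assemble the $a_i$ by means of Gaussian matrices, as in ([HT99]), but we only need moments. Let $c_i$ be independent $rK\times K$ complex Gaussian matrices, with entries of variance $1/(rK)$. As $K\to\infty$, in probability,
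$$\tr(c_i^*c_j)\to\delta_{ij},\qquad\tr(c_i^*c_jc_k^*c_l)\to\delta_{ij}\delta_{kl}+r^{-1}\delta_{il}\delta_{jk}.$$
View $V=\sum_ic_i\otimes a_i$ as a column of length $r$ over $N_1=\MM_K\otimes N$. Then
$$\|V^*V-1\|_2^2\to\Big\|\sum_ia_i^*a_i-1\Big\|_2^2+\frac1r,\qquad(\tr\otimes\mathrm{id})(V^*PV)\to\sum_ia_i^*Pa_i\ \text{ in norm}.$$

Write $V=V_0|V|$, where $V_0$ is the first column of a unitary in $\MM_r\otimes N_1$. The positive contraction $Y=V_0^*PV_0\in\MM_K\otimes\BB(L^2N)$ satisfies
$$Y\leq2V^*PV+2(|V|-1)^2.$$
The last term lies in $N_1$ and has trace at most $2\|V^*V-1\|_2^2$. Fix a large $K$ and a typical choice of the $c_i$. Average first over the Weyl unitaries of $\MM_K$, then over unitaries of $N$ given by (F1). We get a list of unitaries $w_j\in N_1$ with $\|\E_j\,w_j^*Yw_j\|<4/r\leq\delta$. By repeating the list and adding a few terms, we may assume that its length is $D_0^{2^i}$ for some $i$.

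Decompose $M=\MM_r\otimes\MM_K\otimes M_1$. Let $(p_j)$ now be a partition in $M_1$ into $D_0^{2^i}$ projections of equal trace, and put $W=\sum_jp_j\otimes w_j$. Then $W^*YW=\sum_jp_j\otimes w_j^*Yw_j$ is diagonal. Lemma 1.6 gives a standard $q_1\in M_1\otimes N_1$ of trace $1/D_0$ with $\|Y^{1/2}Wq_1\|\leq2\delta^{1/2}$. The projection $q=V_0Wq_1W^*V_0^*$ is standard in $M\otimes N$, has trace $1/(rD_0)$, and satisfies $\|Pq\|=\|Y^{1/2}Wq_1\|\leq2\delta^{1/2}$.

\smallskip
{\it Case} (b). Approximate $b$ by a finite sum of elementary tensors, and apply (F4) and Chebyshev's inequality to their legs. We get matrix subalgebras $B_i\subset R_i$ and projections $e_i\in R_i$ of trace $<\delta$ such that
$$\|(b-b')f\|\leq\delta,\qquad f=1\otimes(1-e_1)\otimes\cdots\otimes(1-e_k),$$
where $b'$ is the expectation of $b$ onto the II$_1$ factor $M\otimes B_1\otimes\cdots\otimes B_k$. This factor contains a projection $q_0$ of trace $1/2$ with
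$$\Big\|q_0\Big(b'+\sum_iE_{B_i}(e_i)\Big)q_0\Big\|\leq2(k+1)\delta.$$

Let $n=\lceil9\delta^{-2}\rceil$ and apply (F2) to the inclusions $B_i'\cap R_i\subset R_i$. We get projections $q_i\in B_i'\cap R_i$ of trace $1/(2n)$ with $\|q_i(e_i-E_{B_i}(e_i))q_i\|\leq\delta$. The projections $q_0,\dots,q_k$ commute. Their product $q$ has trace $t=\frac12(2n)^{-k}$, and it is standard because it lies in the product of $M$ with a matrix subalgebra of $A_0$. Since $1-f\leq\sum_ie_i$, we have $\|(1-f)q\|^2\leq(3k+2)\delta$. Therefore
$$\|qbq\|\leq\|qb'q\|+\delta+\|(1-f)q\|\leq(2k+3)\delta+((3k+2)\delta)^{1/2},$$
which is at most $\eps$ for small $\delta$.
\end{proof}

\begin{lemma}
There is $\delta>0$ such that, if $e\in A$ is a standard projection and $b\in A_+$ satisfies $d_\tau(b)<\delta\tau(e)$, then $b\precsim e$.
\end{lemma}

\begin{proof}
Take $\delta,t$ from Lemma 1.8 for $\eps=1/4$. Let $1=e_0\geq e_1\geq\cdots$ be projections in $M$ with $\tau(e_i)=(1-t)^i$, and let $m$ be least with $\tau(e_m)\leq\tau(e)$. We prove the statement for $b\in e_iAe_i$ by downward induction on $i$. It is clear for $i=m$.

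Let $i<m$ and $\eta>0$. Put $c=(b-\eta)_+$ and $g=\min(b/\eta,1)$, so that $cg^{1/2}=c$. The normalized trace of $g$ in $e_iAe_i$ is less than $\delta$. Lemma 1.8, applied in this corner, gives a projection $q\leq e_i$ with $g^{1/2}qg^{1/2}\leq1/4$ and with $e_i-q$ unitarily conjugate to $e_{i+1}$. Thus $c(e_i-q)c\geq\frac34c^2$, and so $c\precsim(e_i-q)c^2(e_i-q)$.

This last element has $d_\tau\leq d_\tau(b)$ and is unitarily conjugate to an element of $e_{i+1}Ae_{i+1}$. By induction, $c\precsim e$. Since $\eta$ was arbitrary, $b\precsim e$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $\mathcal M$ be the II$_1$ factor generated by $A$ in the representation given by $\tau$.

We first note that every nonzero $b\in A_+$ satisfies $e\precsim b$ for some nonzero standard projection $e$. By Kirchberg's slice lemma (4.1.9 in [R02]), $p\otimes c\precsim b$ for a nonzero projection $p\in M$ and a nonzero positive $c\in A_0$. As $A_0$ is simple, $1\precsim c\otimes1_n$ for some $n$. So we can take $e=p_0\otimes1$, with $\tau(p_0)$ rational and $0<n\tau(p_0)\leq\tau(p)$.

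\smallskip
{\it Strict comparison.} Matrix algebras over $A$ have the same form as $A$, so let $a,b\in A_+$ with $d_\tau(a)<d_\tau(b)$. Let $p\in\mathcal M$ be the support of $b$. By Kaplansky's theorem, an element of $p\mathcal Mp$ with uniform distribution on $[0,1]$ can be approximated in $\|\cdot\|_2$ by a positive contraction $h\in\overline{bAb}$. For $s<1$ close to $1$ and a good enough approximation, the orthogonal elements $b_1=h(s-h)_+$ and $b_2=(h-s)_+$ satisfy $d_\tau(b_1)>d_\tau(a)$ and $b_2\neq0$. Fix a nonzero standard $e\precsim b_2$.

Let $\eta>0$ and $g=\min(a/\eta,1)$. In $\mathcal M$, the support of $g$ is subequivalent to that of $b_1$. By Kaplansky's theorem again, there are elements $y=v^*b_1^{1/n}v$, with $v\in A$, for which $\|g-y\|_2$ is arbitrarily small. The element $y'=(g-y-\frac12)_+$ has $d_\tau(y')\leq4\|g-y\|_2^2$, so by Lemma 1.9 we can arrange that $y'\precsim e$. Since $g-\frac12\leq y+y'$,
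$$(a-\eta)_+\precsim(g-\tfrac12)_+\precsim y\oplus y'\precsim b_1\oplus b_2\precsim b.$$
Hence $a\precsim b$.

\smallskip
{\it Quasitraces.} The dimension function of a normalized $2$-quasitrace agrees with $d_\tau$ on standard projections, since their traces are rational. By strict comparison it equals $d_\tau$, so the quasitrace is $\tau$.

\smallskip
{\it Stable rank one.} Since $A$ is simple and finite, it suffices by (Section 3 in [R91]) to approximate by invertibles any $x$ such that $xb=bx=0$ for some nonzero $b\geq0$. The algebra $\overline{bAb}$ contains two orthogonal equivalent nonzero projections $e_1,e_2$. Put $f=1-e_1-e_2$, so that $x\in fAf$.

Let $\eta>0$. By polar decomposition in $f\mathcal Mf$ and Kaplansky's theorem, there is a unitary $u\in fAf$ such that $y=u^*x-|x|$ has $\|y\|_2^2<\eta^2\tau(e_1)$. Strict comparison gives $(|y|-\eta)_+\precsim e_1$. So $y$ is within $2\eta$ of a product $cd$, with $c\in fAe_1$ and $d\in e_1Af$.

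Put $g=|x|+\eta f$ and $c'=g^{-1}c$, the inverse being taken in $fAf$. Then $u^*x$ is within $3\eta$ of
$$g+cd+\eta e_1=(g+\eta e_1+e_2)(f+c'd+e_1),$$
where the first factor is invertible. Elementary row and column operations take the second factor to $f+w$, with $w=e_1+dc'\in e_1Ae_1$. Indeed, $f+c'd$ and $w$ are the two Schur complements of $\left(\begin{smallmatrix}f&-c'\\d&e_1\end{smallmatrix}\right)$. Multiplying by a unitary that acts as the identity on $f$ and exchanges $e_1$ with $e_2$, we turn $w$ into an element of square zero in $(1-f)A(1-f)$. Thus $f+w$ is a limit of invertibles. Since $\eta$ was arbitrary, so is $x$.

\smallskip
{\it Real rank zero.} We argue as in (Section 7 in [R92]). By (Theorem 2.6 in [BP91]), it suffices to find, for $b\geq0$ and $\eta>0$, a projection $p\in\overline{bAb}$ with $\|b-pb\|\leq2\eta$. If the spectrum of $b$ misses $(0,\eta)$, take the support of $b$.

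Otherwise $d_\tau((b-\eta)_+)<d_\tau(b)$. Choose a standard projection whose trace lies strictly between these numbers. By strict comparison, it is equivalent to a projection $p'\in\overline{bAb}$ with $(b-\eta)_+\precsim p'$. Since $\overline{bAb}$ has stable rank one, (Proposition 2.4 in [R92]) gives a unitary $u$ in its unitization with $u(b-2\eta)_+u^*\in p'Ap'$. Take $p=u^*p'u$.
\end{proof}

\section{Further remarks}

A tracial C$^*$-algebra $(A,\tau)$ is {\it selfless} ([Ro25]) if its diagonal embedding into some norm ultrapower extends to a trace preserving embedding of the reduced free product $A*C(\mathbb T)$. By (Theorem 1.1 in [Ro26]), every infinite dimensional simple unital monotracial C$^*$-algebra with strict comparison with respect to its trace is selfless. The Theorem thus gives:

\begin{corollary}
Every finite spatial tensor product of $\mathrm{II}_1$ factors is selfless. If $M,N$ are non-amenable $\mathrm{II}_1$ factors, then $M\otimes N\otimes C$ is selfless for every simple unital C$^*$-algebra $C$ with a unique tracial state.
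\end{corollary}

\begin{remark}
In part (ii) of the Theorem, nothing is assumed about the Cuntz semigroup, the ranks or the quasitraces of $C$. Only its simplicity and its Dixmier property are used, and the latter without any bound on the number of unitaries. The constants in Lemmas 1.8 and 1.9 are nevertheless absolute in this case.
\end{remark}

\begin{remark}
We do not answer the question in ([KE26]) for general selfless algebras. In particular, we do not decide whether $M\otimes C$ has strict comparison for a single II$_1$ factor $M$ and an arbitrary simple unital monotracial $C$. Lemma 1.5 needs only one non-amenable factor, but its error terms $P_s$ live in an algebra containing that factor. To apply the lemma to these terms in turn, we need a second non-amenable factor commuting with them.
\end{remark}

\begin{thebibliography}{GJKPR26}

\bibitem[BP91]{BP91} L.G. Brown, G.K. Pedersen: {\it C$^*$-algebras of real rank zero}, J. Funct. Anal. {\bf 99} (1991), 131--149.

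\bibitem[CG88]{CG88} B. Chor, O. Goldreich: {\it Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. {\bf 17} (1988), 230--261.

\bibitem[CSW14]{CSW14} K.-M. Chung, Y. Shi, X. Wu: {\it Physical randomness extractors: generating random numbers with minimal assumptions}, arXiv:1402.4797.

\bibitem[C76]{C76} A. Connes: {\it Classification of injective factors}, Ann. of Math. {\bf 104} (1976), 73--115.

\bibitem[CY14]{CY14} M. Coudron, H. Yuen: {\it Infinite randomness expansion with a constant number of devices}, Proc. 46th ACM Symposium on Theory of Computing, 2014.

\bibitem[DP22]{DP22} S. Das, J. Peterson: {\it Poisson boundaries of $\mathrm{II}_1$ factors}, Compos. Math. {\bf 158} (2022).

\bibitem[D99]{D99} K. Dykema: {\it The stable rank of tensor products of free product C$^*$-algebras}, J. Operator Theory {\bf 41} (1999), 139--149.

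\bibitem[F26]{F26} X. Fu: {\it Stable rank one and Jiang--Su stability of tensor products}, arXiv:2612.35685.

\bibitem[GJKPR26]{G26} D. Gao, M. Junge, S. Kunnawalkam Elayavalli, G. Patchell, L. Robert: {\it Selfless C$^*$-correspondences, operator valued C$^*$-probability spaces and completely positive maps}, arXiv:2607.20361.

\bibitem[H85]{H85} U. Haagerup: {\it A new proof of the equivalence of injectivity and hyperfiniteness for factors on a separable Hilbert space}, J. Funct. Anal. {\bf 62} (1985), 160--201.

\bibitem[H16]{H16} U. Haagerup: {\it A new look at C$^*$-simplicity and the unique trace property of a group}, in ``Operator Algebras and Applications'', Abel Symposia {\bf 12}, Springer, 2016.

\bibitem[HT99]{HT99} U. Haagerup, S. Thorbj\o rnsen: {\it Random matrices and K-theory for exact C$^*$-algebras}, Doc. Math. {\bf 4} (1999), 341--450.

\bibitem[HZ84]{HZ84} U. Haagerup, L. Zsid\'o: {\it Sur la propri\'et\'e de Dixmier pour les C$^*$-alg\`ebres}, C. R. Acad. Sci. Paris {\bf 298} (1984), 173--176.

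\bibitem[Ha07]{Ha07} M.B. Hastings: {\it Random unitaries give quantum expanders}, Phys. Rev. A {\bf 76} (2007), 032315.

\bibitem[KK17]{KK17} M. Kalantar, M. Kennedy: {\it Boundaries of reduced C$^*$-algebras of discrete groups}, J. Reine Angew. Math. {\bf 727} (2017), 247--267.

\bibitem[KO95]{KO95} K. Kodaka, H. Osaka: {\it Real rank of tensor products of C$^*$-algebras}, Proc. Amer. Math. Soc. {\bf 123} (1995), 2213--2215.

\bibitem[KE26]{KE26} S. Kunnawalkam Elayavalli: {\it On a selfless path}, arXiv:2611.39904.

\bibitem[Os99]{Os99} H. Osaka: {\it Certain C$^*$-algebras with non-zero real rank and extremal richness}, Math. Scand. {\bf 85} (1999), 79--86.

\bibitem[Oz25]{Oz25} N. Ozawa: {\it Proximality and selflessness for group C$^*$-algebras}, arXiv preprint, 2025.

\bibitem[P92]{P92} S. Popa: {\it Free independent sequences in type $\mathrm{II}_1$ factors and related problems}, Ast\'erisque {\bf 232} (1995), 187--202.

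\bibitem[P22]{P22} S. Popa: {\it On the paving size of a subfactor}, arXiv preprint, October 2022.

\bibitem[RVW02]{RVW02} O. Reingold, S. Vadhan, A. Wigderson: {\it Entropy waves, the zig-zag graph product, and new constant-degree expanders}, Ann. of Math. {\bf 155} (2002), 157--187.

\bibitem[Ro25]{Ro25} L. Robert: {\it Selfless C$^*$-algebras}, Adv. Math. {\bf 478} (2025).

\bibitem[Ro26]{Ro26} L. Robert: {\it Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem[R91]{R91} M. R\o rdam: {\it On the structure of simple C$^*$-algebras tensored with a UHF-algebra}, J. Funct. Anal. {\bf 100} (1991), 1--17.

\bibitem[R92]{R92} M. R\o rdam: {\it On the structure of simple C$^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. {\bf 107} (1992), 255--269.

\bibitem[R02]{R02} M. R\o rdam: ``Classification of nuclear, simple C$^*$-algebras'', Encyclopaedia Math. Sci. {\bf 126}, Springer, 2002.

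\bibitem[SV26]{SV26} A. Seth, E. Vilalta: {\it Continuous functions over a pure C$^*$-algebra}, arXiv:2602.14809.

\end{thebibliography}

\end{document}
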